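\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rt}{rt}

\title[Sharp asymptotics for the writhe of thick knots]{Sharp asymptotics for the writhe of thick knots and applications to signatures and linking numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed curves of length $L$ in $\R^3$ having an embedded tubular neighborhood of radius one. Their writhe is known to be of order at most $L^{4/3}$. We show that the maximal writhe is asymptotic to $w_*L^{4/3}$, where $w_*$ is the largest helicity of a divergence--free field with $\int|B|\le1$ and $|B|\le 1/(2\sqrt3)$, and that almost extremal curves converge, along subsequences, to extremal fields. Our second result is that the writhe equals minus twice the signature of the knot, up to an error $O(L)$. As applications, we obtain the exact asymptotics of the least ropelength of a knot with large signature, and of a link with short components and large linking number.

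\bigskip
\noindent{\em MSC-class: 57K10, 49Q10, 53A04, 52C15.}
\end{abstract}

\maketitle

\section{Introduction}

Closed curves surrounded by an embedded tube of radius one are the standard model for knots tied in a rope or in a polymer. The writhe of such a curve measures how much it coils around itself. The following example shows how large it can be. Take a bundle of $n^2$ parallel strands, give it a full twist and bend it into a ring with diameter of order $n$. The total length $L$ has order $n^3$. Each strand winds once around every other one, so the writhe has order $n^4$, that is $L^{4/3}$. Constructions of this kind were given by G. Buck \cite{B} and by J. Cantarella, R. Kusner and J. Sullivan \cite{CKS1}. The exponent cannot be increased. This was proved for the crossing number by G. Buck and J. Simon \cite{BS}, while J. Cantarella, D. DeTurck and H. Gluck \cite{CDG} obtained
\begin{equation}\label{cdg}
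|\Wr|<\tfrac14\,L^{4/3}.
\end{equation}

\smallskip

These results determine the order of growth and leave the constant open. One would like to know (i) whether the maximal writhe divided by $L^{4/3}$ has a limit, (ii) what the limit is, and (iii) what the extremal curves look like. To our knowledge, even the first question has remained unanswered.

\smallskip

The first part of the paper answers these questions (Theorem \ref{main}). The limit is the value $w_*$ of a variational problem for the helicity of a vector field. The relation between helicity and linking goes back to H.K. Moffatt \cite{M} and V.I. Arnold \cite{A}. It was used by M. Freedman and Z.--X. He \cite{FH} to bound energies of knotted fields, and it underlies \eqref{cdg}, which is proved by spreading a flux over the tube. Two further facts are needed to get the exact constant. On one hand, however the rope is bent, its net flux per unit area cannot exceed, on large scales, that of a hexagonal array of straight tubes. On the other hand, every divergence--free field respecting this bound can be imitated by a single rope. The second fact is the delicate one, since the flow of the field shears any packing of strands and almost no free space is available to repair it. We rearrange the strands by means of the permutation routing of N. Alon, F. Chung and R. Graham \cite{ACG}. Grid routing has been applied to well separated discs in motion planning \cite{D}. Here it has to work at densities arbitrarily close to the maximal one.

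\smallskip

The writhe is not a knot invariant. In the second part we show that it differs by $O(L)$ from one, namely from minus twice the signature (Theorem \ref{sign}). The proof adapts to thick curves the normal surface argument by which A. Davies, A. Juh\'asz, M. Lackenby and N. Toma\v sev \cite{DJLT} compare the signature of a hyperbolic knot with its cusp geometry. The same factor two appears in the theorem of J.--M. Gambaudo and \'E. Ghys \cite{GG} on the asymptotic signature of ergodic flows.

\smallskip

Combining the two parts, we find how much rope is asymptotically needed to reach a given signature, or a given linking number with short components (Theorem \ref{appl}). For large torus knots we obtain that the ropelength is at least $6.59$ times the $3/4$ power of the crossing number. The general bound of \cite{BS} has coefficient $1.10$.

\section{Model and results}

We call \emph{rope} a finite union $K\subset\R^3$ of disjoint, oriented, simple closed $C^{1,1}$ curves such that every point at distance less than $1$ from $K$ has a unique nearest point on $K$. We write $|K|$ for its length and $t$ for its unit tangent. The \emph{ropelength} of a knot type is the infimum of the lengths of the ropes representing it. We shall use the following standard facts (cf. \cite{LSDR}, \cite{CKS2}).
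\begin{itemize}
\item[(R1)] A $C^{1,1}$ link is a rope if and only if its curvature is at most $1$ and every chord normal to it at both ends has length at least $2$.
\item[(R2)] Two points of a rope at distance $u<2$ are joined by an arc of the rope of length at most $2\arcsin(u/2)<\pi$.
\item[(R3)] The part of a rope inside a ball of radius $r\ge1$ has length at most $Cr^3$.
\end{itemize}
Unless otherwise stated, $C$ denotes an absolute constant which may change from line to line.

Let $\kappa(x)=x/(4\pi|x|^3)$. The \emph{writhe} of a rope is
\begin{equation}\label{writhe}
\Wr(K)=\int_K\int_K \bigl(t(x)\times t(y)\bigr)\cdot\kappa(x-y)\,ds(x)\,ds(y).
\end{equation}
If $K$ has components $K_i$, its \emph{total linking number} is $\Lk(K)=\sum_{i<j}\Lk(K_i,K_j)$, and Gauss' formula gives
\begin{equation}\label{split}
\Wr(K)=2\Lk(K)+\sum_i\Wr(K_i).
\end{equation}
The \emph{helicity} of a vector field $B\in L^1\cap L^\infty(\R^3)$ is
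$$
H(B)=\iint\bigl(B(x)\times B(y)\bigr)\cdot\kappa(x-y)\,dx\,dy .
$$
Let $\rho=1/(2\sqrt3)$, the number of discs per unit area in the hexagonal packing of unit discs. We set
$$
\cB=\bigl\{B:\ \operatorname{div}B=0,\ \|B\|_\infty\le\rho,\ \|B\|_1\le1\bigr\},\qquad w_*=\sup_{B\in\cB}H(B),
$$
the divergence being taken in the sense of distributions. Since $\kappa\in L^1+L^\infty$, the constant $w_*$ is finite. By scaling and reflection, every divergence--free field satisfies
\begin{equation}\label{scale}
|H(B)|\le w_*\bigl(\|B\|_\infty/\rho\bigr)^{2/3}\|B\|_1^{4/3}.
\end{equation}
Finally, to a rope $K$ and a scale $R$ we associate a positive measure and a vector measure by
$$
m_{K,R}(f)=R^{-3}\int_K f(x/R)\,ds,\qquad T_{K,R}(X)=R^{-3}\int_K X(x/R)\cdot t\,ds .
$$

Our main result is the following.

\begin{Th}\label{main}\hfill
\begin{itemize}
\item[i)] Every rope $K$ of length $L$ satisfies $|\Wr(K)|\le w_*L^{4/3}+CL^{7/6}$.
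\item[ii)] Let $W(L)$ be the supremum of the writhe over connected ropes of length at most $L$. Then
$$\lim_{L\to\infty}L^{-4/3}\,W(L)=w_*.$$
\item[iii)] Let $K_n$ be ropes of length $R_n^3\to\infty$ with $R_n^{-4}\Wr(K_n)\to w_*$. After translating the ropes and passing to a subsequence, $T_{K_n,R_n}$ and $m_{K_n,R_n}$ converge weakly to $B\,dx$ and $|B|\,dx$ respectively, for some $B\in\cB$ with $H(B)=w_*$.
\end{itemize}
\end{Th}

In particular $w_*$ is attained. Moreover, in an almost extremal rope most of the length lies in a region of size $L^{1/3}$, where nearby strands are mostly parallel. We do not have a closed expression for $w_*$, but we can locate it within a factor two.

\begin{Pro}\label{num}
We have $0.041<w_*\le(192\pi^2)^{-1/3}<0.081$.
\end{Pro}

We write $\sigma(K)$ for the signature of a knot, with the convention that the right--handed trefoil has signature $-2$.

\begin{Th}\label{sign}
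Every connected rope $K$ satisfies $|\Wr(K)+2\sigma(K)|\le C|K|$.
\end{Th}

Hence, within a fixed knot type, the writhe grows at most linearly with the length. The two theorems have the following topological consequences.

\begin{Th}\label{appl}\hfill
\begin{itemize}
\item[i)] The least ropelength of a knot with $|\sigma|\ge N$ is asymptotic to $(2N/w_*)^{3/4}$ as $N\to\infty$.
\item[ii)] As $p,q\to\infty$, the ropelength of the $(p,q)$--torus knot is at least $(w_*^{-3/4}-o(1))(pq)^{3/4}$, and $w_*^{-3/4}>6.59$.
\item[iii)] Suppose that $N^{-1/4}\theta_N\to\infty$ and $N^{-3/4}\theta_N\to0$. The least length of a rope with total linking number at least $N$, all of whose components have length at most $\theta_N$, is asymptotic to $(2N/w_*)^{3/4}$.
\end{itemize}
\end{Th}

Point (ii) is only a lower bound. For links whose components are pairwise linked, bounds of this kind follow from the cone method of \cite{CKS2}. Point (iii) does not cover links with two components. For these, \eqref{split} and Theorem \ref{main}, applied before and after reversing one component, give $|\Lk|\le\frac12w_*L^{4/3}+CL^{7/6}$. We do not claim that this last constant is optimal.

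\subsection{Outline of the paper}
In Section \ref{s3} we associate a vector field to a rope. Section \ref{s4} deals with motions of discs in the plane, which we use in Section \ref{s5} to build a rope from a vector field. Theorems \ref{main}, \ref{sign} and \ref{appl} are proved in Sections \ref{s6}, \ref{s7} and \ref{s8}, and Proposition \ref{num} in Section \ref{s9}.

\section{From ropes to vector fields}\label{s3}

Let $K$ be a rope of length $L$, and call $g(x,y)$ the integrand in \eqref{writhe}.

\begin{Le}\label{near}
For $x\in K$ and $r\ge1$ we have $\int_{K\cap\{|x-y|<r\}}|g(x,y)|\,ds(y)\le Cr$.
\end{Le}

\begin{proof}
If $|x-y|<2$, by (R2) the two points are joined by an arc of length $s\le\frac\pi2|x-y|$. The curvature bound gives $t(y)=t(x)+O(s)$ and $y-x=\pm s\,t(x)+O(s^2)$. The triple product of $t(x)$, $t(y)$ and $x-y$ is then $O(s^3)$, so $g$ is bounded. For $|x-y|\ge2$ we use $|g|\le|x-y|^{-2}$ and sum over dyadic shells by (R3).
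\end{proof}

Given $\ell\ge1$, let $G$ be the centered Gaussian density on $\R^3$ with covariance $\ell^2 I$, and set
$$B_{K,\ell}(x)=\int_K G(x-y)\,t(y)\,ds(y).$$
This field is divergence--free because $K$ is closed, and $\|B_{K,\ell}\|_1\le L$.

\begin{Le}\label{flux}
We have
$$\|B_{K,\ell}\|_\infty\le\rho+C/\ell,\qquad |\Wr(K)-H(B_{K,\ell})|\le C\ell L .$$
\end{Le}

\begin{proof}
For the first bound it is enough to estimate $B_{K,\ell}(0)\cdot\nu$ for a unit vector $\nu$. For almost every $h$, the plane $\Pi_h=\{x\cdot\nu=h\}$ meets $K$ transversally in finitely many points, and
\begin{equation}\label{coarea}
B_{K,\ell}(0)\cdot\nu=\int dh\sum_{x\in K\cap\Pi_h}\operatorname{sgn}(t(x)\cdot\nu)\,G(x).
\end{equation}
The signs alternate along each component. Whenever a positive crossing is followed by a negative one after an arc of length less than $\pi$, we pair the two. These arcs are disjoint and lie within distance $\pi$ of $\Pi_h$. Hence the pairs contribute to \eqref{coarea} at most $2\pi\int_K|\nabla G|\,ds$, which is bounded by $C/\ell$ due to (R3).

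By (R2), the unpaired positive crossings are at mutual distance at least $2$. Oler's inequality \cite{O} states that a convex plane region of area $A$ and perimeter $P$ contains at most $\rho A+P/4+1$ such points. A disc of radius $r$ thus contains at most $\rho\pi r^2+\pi r/2+1$ of them. Write $G=G_1(h)G_2(r)$, where $r$ is the distance from the axis $\R\nu$ and $G_1,G_2$ are the Gaussian densities in dimensions one and two. The sum of $G_2$ over the unpaired positive crossings is at most
$$\int_0^\infty\bigl(\rho\pi r^2+\tfrac\pi2r+1\bigr)\bigl(-G_2'(r)\bigr)\,dr\le\rho+C/\ell .$$
We drop the unpaired negative crossings and integrate against $G_1(h)\,dh$. This gives the first bound.

The helicity of $B_{K,\ell}$ is obtained from \eqref{writhe} by replacing $\kappa$ with $\kappa*G*G$. By Newton's theorem, the latter equals $\kappa(x)\,\mathbb P(|Z|\le|x|)$, where $Z$ has density $G*G$. Lemma \ref{near} then bounds the difference by $CL\,\mathbb E(1+|Z|)\le C\ell L$.
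\end{proof}

For $\delta\in(0,1)$ we fix a continuous cutoff of $\kappa$, equal to $\kappa$ on $\{\delta\le|x|\le1/\delta\}$, vanishing outside $\{\delta/2\le|x|\le2/\delta\}$ and bounded by $|\kappa|$. Let $H_\delta$ be the corresponding quadratic form on vector measures. Suppose that $L\le MR^3$ and $R\ge1/\delta$, and that $\|B\|_1,\|B\|_\infty\le M$. Using Lemma \ref{near} for the rope, we get
\begin{equation}\label{cut}
|R^{-4}\Wr(K)-H_\delta(T_{K,R})|\le C(M)\delta,\qquad |H(B)-H_\delta(B\,dx)|\le C(M)\delta\|B\|_1 .
\end{equation}

\begin{Le}\label{cont}
Suppose that $R_n\to\infty$, that the sets $K_n/R_n$ lie in a fixed ball, and that $T_{K_n,R_n}\to B\,dx$ weakly, with $B$ bounded. Then $R_n^{-4}\Wr(K_n)\to H(B)$.
\end{Le}

\begin{proof}
By (R3) the measures have bounded total variation. Hence $H_\delta(T_{K_n,R_n})\to H_\delta(B\,dx)$ for each $\delta$, and we conclude by \eqref{cut}.
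\end{proof}

\section{Rearrangements of dense packings}\label{s4}

\subsection{A packing with lanes}
Fix $b<\rho$. We choose $d\in(2,3)$ so that the hexagonal lattice with spacing $d$ has more than $b$ points per unit area. We tile the plane by square \emph{cells} of side $a$. In one cell we keep the points of this lattice, with rows taken horizontal, which lie at distance at least $10d$ from the boundary. Repeating this patch in all cells we get an $a\Z^2$--periodic set $\Lambda$, with $k$ points per cell. We take $a$ so large that
$$\rho_\Lambda:=k/a^2>b .$$
In this section constants may depend on $\Lambda$. By a \emph{motion} we mean a finite family of Lipschitz paths in the plane which, at every time, are at mutual distance at least $d$.

\begin{Le}\label{swap}
Two points of $\Lambda$ in the same cell, or in cells sharing a side, can be exchanged by a motion of the points of these cells. The motion brings all other points back to their places and stays inside the union of the cells, at distance at least $d$ from its boundary.
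\end{Le}

\begin{proof}
To extract a point from its patch, we raise all the rows above it by $2d$ and lift the point by $d$. We then slide it horizontally until it is at distance $5d$ from a vertical side of the cell, and lower the rows again. No distance falls below $d$. We extract one of the two given points to the left and the other to the right. The margins have width $10d$, so the two points can exchange their positions by moving in the margins. Finally we reverse the two extractions.
\end{proof}

\subsection{Permutations in linear time}
A \emph{layer} on a finite connected graph $\Gamma$ is a product of disjoint transpositions along edges. The routing number $\rt(\Gamma)$ is the least $r$ such that every permutation of the vertices is a product of $r$ layers. By \cite{ACG}, $\rt(\Gamma)$ is at most three times the number of vertices, it is at most $2$ for a complete graph, and Cartesian products satisfy
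\begin{equation}\label{acg}
\rt(\Gamma\times\Gamma')\le2\rt(\Gamma)+\rt(\Gamma').
\end{equation}

\begin{Le}\label{route}
Let $U$ be a union of $m$ squares of the grid $na\Z^2$, connected through common sides. Every permutation of $\Lambda\cap U$ is realized in unit time by a motion inside $U$ with speed at most $C(m)\,n$.
\end{Le}

\begin{proof}
Suppose first that $m\le2$. Then $\Lambda\cap U$ is the vertex set of the product of a complete graph on $k$ vertices and of two paths with at most $2n$ vertices. By \eqref{acg} every permutation is a product of $Cn$ layers. In a layer each cell takes part in at most $k$ transpositions. The layer therefore splits into at most $2k+1$ rounds, in each of which different transpositions use different cells. By Lemma \ref{swap} a round can be performed at unit speed in bounded time. Rescaling time, we get the claim.

In general, we regard $\Lambda\cap U$ as the product of a complete graph on $kn^2$ vertices and of the adjacency graph of the $m$ squares. Now $3m+4$ layers suffice. We group the transpositions of a layer according to the square, or pair of adjacent squares, in which they act. There are at most $3m$ groups, and the previous case applies to each of them.
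\end{proof}

\subsection{Moving containers}

\begin{Le}\label{moving}
Let $E_s$, with $s$ in a compact interval $[s_-,s_+]$, be a continuous family of closed elliptical regions centered at the origin. Let $\eta>0$ and let $A<\rho_\Lambda\min_s\operatorname{area}(E_s)$. There is a constant $C'$ such that the following holds for all large $\lambda$. If $N\le A\lambda^2$, then any $N$ distinct points of $\Lambda\cap\lambda E_{s_-}$ can be brought, in any prescribed order, to any $N$ distinct points of $\Lambda\cap\lambda E_{s_+}$ by a motion which has speed at most $C'\lambda$ and lies in $(1+\eta)\lambda E_s$ at time $s$.
\end{Le}

\begin{proof}
Choose $\beta>0$ and a finite partition $(s_i)$ of the interval such that, for $s\in[s_i,s_{i+1}]$, the $\beta$--neighborhood of $E_{s_i}\cup E_{s_{i+1}}$ lies in $(1+\eta)E_s$. For large $\lambda$ we can pick $N$ distinct points of $\Lambda\cap\lambda E_{s_i}$ at each intermediate time $s_i$. Take $n$ with $\beta\lambda/4\le na\le\beta\lambda/2$. The closed squares of the grid $na\Z^2$ which meet $\lambda(E_{s_i}\cup E_{s_{i+1}})$ are connected through common sides, and their number is bounded independently of $\lambda$. On $[s_i,s_{i+1}]$ we apply Lemma \ref{route} to their union and retain only the $N$ relevant paths.
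\end{proof}

\section{From vector fields to ropes}\label{s5}

This section is devoted to the following converse of Lemma \ref{flux}.

\begin{Pro}\label{build}
Let $B\ne0$ be a smooth, compactly supported, divergence--free field with $b:=\|B\|_\infty<\rho$, and let $R_n\to\infty$. There are connected ropes $K_n$ such that
\begin{equation}\label{goal}
\limsup_n R_n^{-3}|K_n|\le\|B\|_1,\qquad \lim_n R_n^{-4}\Wr(K_n)=H(B).
\end{equation}
If $\theta_n/R_n\to\infty$, there are also ropes satisfying \eqref{goal} whose components have length at most $\theta_n$ for large $n$.
\end{Pro}

We take $d$ and $\Lambda$ as in Section \ref{s4}, and fix $\eta>0$ small compared with $d-2$. We first construct curves in the support of $B$, and afterwards dilate them by $R=R_n$.

\subsection{A cross--section}
Let $\phi_u$ be the flow of $B$. Given $x$ with $B(x)\neq0$ and a small $r$, consider the closed disc of radius $r$ centered at $x$ and normal to $B(x)$, and the box which it sweeps in the times $|u|\le r$. By Vitali's theorem, finitely many disjoint such boxes carry all but $\eta$ of $\int|B|$. Let $\Sigma$ be the union of their discs. We take the radii so small that on $\Sigma$ the angle between $B$ and the unit normal $\nu$ is less than $\eta$. We call $\mu$ the measure on $\Sigma$ with density $B\cdot\nu$.

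On the plane of each disc we fix Euclidean coordinates, positively oriented with respect to $\nu$. A \emph{site} is a point of $\Sigma$ whose coordinates belong to $R^{-1}\Lambda$.

The flow preserves volume. By Poincar\'e's recurrence theorem, the first return time $\tau$ and the first return map $P$ of $\Sigma$ are defined $\mu$--almost everywhere, and $P$ is a $\mu$--preserving bijection up to null sets. Almost every $y\in\Sigma$ is \emph{regular}, meaning that $P(y)$ is defined and that neither $y$ nor $P(y)$ lies on the rim of a disc. By transversality, $\tau$ and $P$ are smooth near a regular point.

\subsection{Strands in a thin tube}
Let $y$ be regular, and let $D\subset\Sigma$ be the open disc with center $y$ and small radius $r$. Calling $\Delta$ the closed unit disc, we set
$$\Psi(z,s)=\phi_{s\tau(y+rz)}(y+rz),\qquad z\in\Delta,\ s\in[0,1].$$
The image of $\Psi$ is the \emph{tube} over $D$, and $\gamma=\Psi(0,\cdot)$ is its axis. A \emph{strand} is a curve $x(s)=\Psi(z(s),s)$, with $z:[0,1]\to\Delta$ Lipschitz. The strands with constant $z$ are the field lines of the tube.

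\begin{Le}\label{tube}
There are $r(y),s(y)>0$ such that the following holds for each $r<r(y)$ and all large $R$. Let $N\le R^2\mu(D)$, let $u_1,\dots,u_N$ be distinct sites in $D$ and let $v_1,\dots,v_N$ be distinct sites in $P(D)$. Then there are strands $x_i$ from $u_i$ to $v_i$ such that:
\begin{itemize}
\item[(a)] $|x_i-\gamma|\le\eta$, $|x_i'-\gamma'|\le\eta|\gamma'|$, and the angle between $x_i'$ and $B(x_i)$ is at most $\eta$;
\item[(b)] $x_i$ follows a field line for $s\le s(y)$ and for $s\ge1-s(y)$;
\item[(c)] $|x_i(s)-x_j(s')|\ge(1-C\eta)d/R$ whenever $i\ne j$ and $|s-s'|\le s(y)$.
\end{itemize}
Property (a) also holds for all field lines of the tube.
\end{Le}

\begin{proof}
In this proof $O(\cdot)$ may depend on $y$ and $\eta$, but not on $r$ and $R$. We have
\begin{equation}\label{deriv}
\partial_z\Psi=r\bigl(J_s+O(r)\bigr),\qquad\partial_s\Psi=\gamma'(s)+O(r),
\end{equation}
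where $J_s:\R^2\to\R^3$ is linear and injective, with image transversal to $\gamma'(s)$. Let $M_s$ be $J_s$ followed by the orthogonal projection onto $\gamma'(s)^\perp$. By conservation of flux, $M_s$ multiplies areas by
$$\frac{(B\cdot\nu)(y)}{|B(\gamma(s))|}\ge\frac{(B\cdot\nu)(y)}b .$$
In our coordinates $J_0$ is the identity and $J_1=DP(y)$, which has positive determinant. For $s=0,1$ the projection shortens vectors by a factor between $\cos\eta$ and $1$. Since $SO(2)$ is connected, we can find $s_1>0$ and a smooth path $A_s$ of invertible $2\times2$ matrices, equal to the identity for $s\le2s_1$ and to $DP(y)$ for $s\ge1-2s_1$, such that
\begin{equation}\label{compare}
(1-\eta)|A_sz|\le|M_sz|\le(1+\eta)|A_sz|\qquad\forall z\in\R^2 .
\end{equation}
The regions $E_s=(1+\eta)A_s\Delta$ have area at least $\pi(B\cdot\nu)(y)/b$. Set $\lambda=rR$. Then $N\le(\pi(B\cdot\nu)(y)+O(r))\lambda^2$. As $b<\rho_\Lambda$, for small $r$ Lemma \ref{moving} applies on $[2s_1,1-2s_1]$, with $A$ and $C'$ independent of $r$.

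Let $p,p'\in a\Z^2$ be nearest to $Ry$ and $RP(y)$ respectively. For small $r$ and large $R$, the points $Ru_i-p$ lie in $\Lambda\cap\lambda E_0$ and the points $Rv_i-p'$ lie in $\Lambda\cap\lambda E_1$. Let $\zeta_i(s)$ be the motion from the former to the latter given by Lemma \ref{moving}, and define
$$z_i(s)=(1+\eta)^{-3}\lambda^{-1}A_s^{-1}\zeta_i(s)\in\Delta,\qquad s\in[2s_1,1-2s_1].$$
We set $z_i=(u_i-y)/r$ on $[0,s_1]$ and $z_i=(P^{-1}(v_i)-y)/r$ on $[1-s_1,1]$, and interpolate linearly on the two remaining intervals. Then $z_i'=O(1)$, so (a) follows from \eqref{deriv} for small $r$. Property (b) holds if $s(y)\le s_1$.

We claim that, for $i\neq j$ and all $s$,
\begin{equation}\label{apart}
|A_s(z_i(s)-z_j(s))|\ge(1-C\eta)\,d/\lambda .
\end{equation}
On the middle interval this holds by construction. For $s\le2s_1$ the vector on the left is $(u_i-u_j)/r$ times a factor in $[(1+\eta)^{-3},1]$. For $s\ge1-2s_1$ it equals $(v_i-v_j)/r$ up to a relative error $C\eta+O(r)$. Distinct sites are at distance at least $d/R$, so the claim follows.

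Write $\xi=z_i(s)-z_j(s)$. By \eqref{deriv},
$$x_i(s)-x_j(s')=rJ_s\xi+(s-s')\gamma'(s)+O\bigl((r+|s-s'|)(r|\xi|+|s-s'|)\bigr).$$
By transversality, the sum of the first two terms has norm comparable to $r|\xi|+|s-s'|$. The error is thus at most $\eta$ times this norm if $r(y)$ and $s(y)$ are small. The same norm is at least $r|M_s\xi|$. Now (c) follows from \eqref{compare} and \eqref{apart}.
\end{proof}

\subsection{Closing up the strands}
By Vitali's theorem we cover almost all of $\Sigma$ by countably many discs $D_i$ as in Lemma \ref{tube}, with disjoint closures. A point of a tube which is not in $\Sigma$ determines $i$, $z$ and $s$ through its last visit to $\Sigma$. In particular, different tubes meet only in $\Sigma$. Let $\gamma_i$ be the axis of the $i$--th tube, and set
$$f_{ij}=\mu\bigl(P(D_i)\cap D_j\bigr),\qquad\text{so that}\qquad\sum_jf_{ij}=\sum_jf_{ji}=\mu(D_i).$$

We claim that $f=\sum_\alpha c_\alpha\mathbf 1_\alpha$, where $c_\alpha\ge0$ and $\alpha$ runs over the finite directed simple cycles of indices, loops included. Indeed, enumerate the cycles and subtract from $f$, one after the other, the largest multiple of each which leaves it nonnegative. The remainder has finite mass and equal row and column sums, and its support contains no cycle. If it were nonzero, it would be proportional to the two--step law of a stationary Markov chain, and recurrence would produce a cycle. This proves the claim.

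By (a), $\sum_i\mu(D_i)|\gamma_i|\le(1-\eta)^{-1}\|B\|_1$. We can therefore retain finitely many cycles, with $c_\alpha>0$, in such a way that
\begin{equation}\label{lost}
\sum_i\bigl(\mu(D_i)-\mu_i\bigr)|\gamma_i|\le\eta ,
\end{equation}
where $\mu_i$ is the sum of $c_\alpha$ over the retained cycles through $i$.

Consider the finite directed multigraph made of $\lfloor c_\alpha R^2\rfloor$ copies of each retained cycle. The open set $P(D_i)\cap D_j$ has area at least $f_{ij}/b$, and $\rho_\Lambda>b$. Hence, for large $R$, we can assign distinct sites of this set to the edges from $i$ to $j$. At each vertex $i$ we may choose any bijection between incoming and outgoing edges, and realize it by strands thanks to Lemma \ref{tube}. The strands join into closed curves. We use two choices:
\begin{itemize}
\item[(I)] we follow the copies of the cycles;
\item[(II)] we follow an Euler circuit in each connected component of the multigraph.
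\end{itemize}
In either case we call $\tilde K$ the union of the closed curves, dilated by $R$.

Let $X$ be a vector field with $\|X\|_{C^1}\le1$. By (a), the integral of $X$ along any strand or field line of the $i$--th tube differs from that along $\gamma_i$ by at most $C\eta|\gamma_i|$, and the same holds for lengths. The tube contains $(\mu_i+o(1))R^2$ strands, and the volume element in flow coordinates is $d\mu\,du$. By \eqref{lost} and the choice of $\Sigma$ we get, for large $R$,
\begin{equation}\label{weak}
\Bigl|T_{\tilde K,R}(X)-\int B\cdot X\Bigr|\le C(B)\eta,\qquad R^{-3}|\tilde K|\le\|B\|_1+C(B)\eta .
\end{equation}

\subsection{Thickness}

\begin{Le}\label{thick}
For large $R$ the following holds.
\begin{itemize}
\item[(i)] Along any arc of $\tilde K$ of length $100$, the unit tangent oscillates by at most $3\eta$.
\item[(ii)] Two points of $\tilde K$ not joined by an arc of length at most $10$ are at distance at least $d-C\eta$.
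\item[(iii)] In case (II), distinct closed curves are at distance at least $cR$, with $c>0$ independent of $R$.
\end{itemize}
\end{Le}

\begin{proof}
Item (i) follows from (a), since $B$ does not vanish on the finitely many tubes in use.

Undo the dilation, and consider two points of the curves whose distance tends to zero as $R\to\infty$. Along a subsequence they have a common limit $x$. If $x\notin\Sigma$, they eventually lie in the same tube, with $s-s'\to0$. Then either they are on the same strand, and the arc between them is nearly straight by (a), or (c) applies. If $x\in\Sigma$, by (b) they lie on short field lines through sites converging to $x$. Either the two sites coincide, and we have again a nearly straight arc, or they are at distance at least $d/R$. In the latter case the expansion ending the proof of Lemma \ref{tube} shows that the points are at distance at least $(\cos\eta-o(1))d/R$. This gives (ii).

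In both situations the two points belong to the same component of the multigraph. For $x\in\Sigma$ this holds because the compact sets $P(\bar D_i)\cap\bar D_j$ are pairwise disjoint. This gives (iii).
\end{proof}

We parametrize $\tilde K$ by arclength and convolve it with a fixed smooth even probability density supported in $[-1,1]$. Call $K$ the result. By item (i), points move by at most $C\eta$, the curvature of $K$ is at most $C\eta$, and no chord of an arc of length at most $10$ is normal to it. By item (ii), the remaining chords have length at least $d-C\eta>2$. Hence $K$ is a rope by (R1), and it still satisfies \eqref{weak}. In case (I) its components have length $O(R)$.

\subsection{Reduction to one component}
In case (II) the rope $K$ has a number of components independent of $R$, each with length of order $R^3$. We join them, one at a time, by bands lying within distance $o(R)$ of straight segments. Set $M=\sqrt R$.

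Choose two original components which have not yet been joined, and a uniform random point on each. By (R3), any limit of the laws of these points, divided by $R$, has a bounded density. Hence, with probability tending to one, the segment between them stays at distance more than $3M$ from the bands already attached. Fix such a segment. Let $o$ be its last point within distance $M$ of the current component from which it starts. Let $o'$ be the next point within distance $M$ of another component. The open balls of radius $M$ centered on $[o,o']$ miss the rope. The two extreme balls touch it at points $p,p'$ of different components, far from earlier bands and, by item (iii), far from each other.

Let $e$ be the unit vector from $p$ to $o$, and let $c(u)$ be the arclength parametrization of the rope with $c(0)=p$. We remove the arc $|u|<5$. In its place we put the two curves $c(u)+ve$, where $(u,v)$ runs along the quarter circle of radius $3$ tangent to the $u$--axis at $(\pm5,0)$ and ending at $(\pm2,3)$, and then along $u=\pm2$, $v\ge3$. Together with the adjacent arcs, this is a $C\eta$--perturbation of a plane figure with curvature at most $1/3$ and doubly normal chords of length $4$.

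For $|u|\le5$ we have $(c(u)-p)\cdot e\ge-C\eta$. Every point $q$ of the rope at bounded distance from $p$ lies outside the ball, so $(q-p)\cdot e\le o(1)$. It follows that
$$|c(u)+ve-q|\ge|c(u)-q|-C\eta\qquad\forall v\ge0 .$$
The new curves therefore keep distance more than $2$ from all other arcs. We do the same at $p'$. We then join the two pairs of curves by a band of width $4$ running near $[o,o']$. There is free space of width $M$ in which to bend the band gently and to twist it so that the orientations match. By (R1) the result is a rope with one component less. The total length added is $O(R)$, so \eqref{weak} is preserved.

\subsection{Conclusion}
For each small $\eta$ and all large $R$ we have ropes of both kinds satisfying \eqref{weak}, contained in a ball of radius $C(B)R$. Let $\eta=\eta_n$ tend to zero slowly enough. Then $T_{K_n,R_n}\to B\,dx$ weakly, the length bound in \eqref{goal} holds, and in case (I) the components have length at most $\theta_n$. Lemma \ref{cont} gives the convergence of the writhe. This proves Proposition \ref{build}.\qed

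\section{Proof of Theorem \ref{main}}\label{s6}

\subsection{Proof of Point (i)}
By Lemma \ref{flux} and \eqref{scale},
$$|\Wr(K)|\le w_*(1+C/\ell)L^{4/3}+C\ell L .$$
Every rope has $L\ge2\pi$, so we may take $\ell=L^{1/6}$.

\subsection{Proof of Point (ii)}
We first show that $w_*$ can be approached by smooth, compactly supported fields. Let $B\in\cB$. The helicity is continuous for the $L^1$ norm on bounded subsets of $L^1\cap L^\infty$, so by mollification we may assume that $B$ is smooth. Testing $\operatorname{div}B=0$ against truncated linear functions gives $\int B=0$. The bounded vector potential of $B$ given by the Biot--Savart law can thus be written as
$$V(x)=\int B(y)\times\bigl(\kappa(x-y)-\kappa(x)\bigr)\,dy .$$
The function $\omega(y)=\int_{1<|x|<2}|\kappa(x-y)-\kappa(x)|\,dx$ is bounded and tends to zero at the origin. By dominated convergence,
$$\frac1r\int_{r<|x|<2r}|V|\le\int\omega(y/r)\,|B(y)|\,dy\longrightarrow0\qquad\text{as }r\to\infty .$$
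Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. The fields $\curl(\chi(\cdot/r)V)$ converge to $B$ in $L^1$ and are bounded by $\rho+O(1/r)$.

Multiplying by a constant slightly less than one, we obtain a smooth, compactly supported, divergence--free field with $\|B\|_\infty<\rho$, $\|B\|_1<1$ and helicity as close to $w_*$ as we wish. Proposition \ref{build}, with $R=L^{1/3}$, gives $\liminf L^{-4/3}W(L)\ge w_*$. The opposite bound is Point (i).

\subsection{Proof of Point (iii)}
Write $m_n$ and $T_n$ for the two measures. We apply the concentration--compactness principle \cite{L} repeatedly to the probability measures $m_n$. Along a subsequence, it yields at most countably many sequences of centers $(x_n^j)_n$, diverging from each other, with two properties. First, the translates of $m_n$ and $T_n$ by $-x_n^j$ converge vaguely to some $m^j$ and $T^j$, with $\sum_jm^j(\R^3)\le1$. Second, the largest $m_n$--mass of a unit ball at distance more than $r$ from $x_n^1,\dots,x_n^J$ tends to zero as $n$, $r$ and $J$ tend to infinity in this order.

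By Lemma \ref{flux} with $\ell=\sqrt{R_n}$, we have $T^j=B^jdx$, where $B^j$ is divergence--free and $|B^j|\le\rho$. Moreover $|B^j|\,dx\le m^j$. The kernel of $H_\delta$ is continuous and compactly supported, so $H_\delta(T_n)\to\sum_jH_\delta(T^j)$. Letting $\delta\to0$ in \eqref{cut} and using \eqref{scale}, we get
$$w_*=\sum_jH(B^j)\le w_*\sum_j\|B^j\|_1^{4/3}.$$
Now $\sum_j\|B^j\|_1\le1$, and $w_*>0$ by Proposition \ref{num}. Hence one field $B^j$ has norm $1$ and helicity $w_*$. Then $m^j=|B^j|\,dx$ is a probability measure, and the corresponding vague convergences are weak convergences.\qed

\section{Proof of Theorem \ref{sign}}\label{s7}

Let $F\subset S^3$ be a compact surface, possibly nonorientable, bounded by a knot $K$. Let $K_F$ be a parallel copy of $K$ on $F$. C. Gordon and R. Litherland \cite{GL} proved that $\sigma(K)+\frac12\Lk(K,K_F)$ is the signature of a symmetric bilinear form on $H_1(F)$. In particular,
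\begin{equation}\label{gl}
|2\sigma(K)+\Lk(K,K_F)|\le2\,b_1(F).
\end{equation}
Setting $L=|K|$, it is thus enough to find $F$ with $b_1(F)\le CL$ and $|\Lk(K,K_F)-\Wr(K)|\le1$. After a slight mollification and a dilation by a factor $2$, we may assume that $K$ is smooth.

Let $c(s)$ be the arclength parametrization of $K$. We transport a unit normal vector parallel along $K$ and rotate it at constant rate so that it closes up. By the formula $\Lk=\Wr+\mathrm{Tw}$ (cf. \cite{F}), a total rotation of at most $2\pi$ suffices to obtain a normal field $n$ whose linking number $e$ with $K$ is \emph{even}, and then $|e-\Wr(K)|\le1$. Since $L\ge2\pi$, we have $|n'|\le2$.

Take a small absolute constant $\delta$, and consider the ribbon $c(s)+u\,n(s)$, $0\le u\le\delta$. We interpolate it linearly on triangles, using steps in $s$ of length between $\delta$ and $2\delta$. The two maps, and their convex combinations, have partial derivatives within $C\delta$ of $c'(s)$ and $n(s)$. By (R2) they are all embeddings. We obtain a polyhedral ribbon $S$, one of whose boundary curves is an inscribed polygon $K'$ isotopic to $K$. The two boundary curves have linking number $e$. By (R3), a unit ball meets at most $C$ triangles of $S$.

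\begin{Le}\label{triang}
There is a triangulation of $S^3$ with at most $CL$ simplices which contains $S$ and $K'$ as subcomplexes.
\end{Le}

\begin{proof}
Start from a cube whose side is a power of $2$ comparable to $L$ and which contains the $2$--neighborhood of $K$. Split a cube into eight whenever its side exceeds $1$ and its concentric triple meets $K$. As $K$ is connected, at most $CL2^{-j}$ cubes of side $2^j$ are split. We end with at most $CL$ cubes. By the splitting rule, the sides of two touching cubes differ at most by a factor $2$, and only unit cubes meet $S$.

For each triangle of $S$ and each cube meeting it, we cut the cube along the plane of the triangle and along the three perpendicular planes through its sides. We get at most $CL$ convex cells. Each has boundedly many faces and touches boundedly many other cells. Subdividing the common faces and coning, one dimension after the other, we triangulate the initial cube with at most $CL$ simplices. Finally we add the cone over its boundary.
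\end{proof}

In the second barycentric subdivision, let $Y$ be the complement of the open regular neighborhood of $K'$. Then $\lambda=S\cap\partial Y$ is a longitude made of edges, with linking number $e$. After one more subdivision, pushing $\lambda$ to one side in the torus $\partial Y$ gives a curve $\lambda'$ which crosses each edge at most once. The edges which it crosses form a $\Z_2$--cocycle on $\partial Y$, with value $1$ on the meridian and $0$ on $\lambda$. Since $e$ is even, the generator of $H^1(Y;\Z_2)$ takes the same values. After adding a coboundary, this generator is represented by a cocycle extending the given one.

On each tetrahedron this cocycle is a coboundary. It therefore either vanishes or splits the four vertices into two classes. In the second case we separate the classes by a triangle or a quadrilateral. These discs fit together into an embedded surface with boundary $\lambda'$ and at most $CL$ cells. We keep the component containing $\lambda'$ and join it to $K'$ by an annulus. The resulting surface $F$ has $b_1(F)\le CL$ and $\Lk(K',K'_F)=e$. By \eqref{gl} the theorem follows.\qed

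\section{Proof of Theorem \ref{appl}}\label{s8}

\subsection{Proof of Points (i) and (ii)}
By Theorems \ref{main} and \ref{sign}, every connected rope of length $L$ satisfies
\begin{equation}\label{sigbound}
2|\sigma(K)|\le w_*L^{4/3}+CL^{7/6}.
\end{equation}
By the same theorems, there are connected ropes of length at most $L$ with $2|\sigma|=(w_*+o(1))L^{4/3}$. This proves Point (i).

For the $(p,q)$--torus knot, consider the pairs $(i,j)$ with $0<i<p$ and $0<j<q$. The signature is the number of pairs with $i/p+j/q\notin(\frac12,\frac32)$, minus the number of the remaining ones \cite{Li}. Hence $\sigma=-pq/2+O(p+q)$. Point (ii) follows from \eqref{sigbound} and Proposition \ref{num}, since $(192\pi^2)^{1/4}>6.59$.

\subsection{Proof of Point (iii)}
Each component of a rope is a rope. Suppose that $|K|=O(N^{3/4})$ and that all components $K_i$ have length at most $\theta_N$. Then Theorem \ref{main} gives
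$$\sum_i|\Wr(K_i)|\le C\sum_i|K_i|^{4/3}\le C\theta_N^{1/3}|K|=o(N).$$
By \eqref{split}, $2\Lk(K)=\Wr(K)+o(N)$. The lower bound on the length now follows from Point (i) of Theorem \ref{main}. For the upper bound, fix $\varepsilon>0$ and take $R^4=(2+\varepsilon)N/w_*$. We apply the second part of Proposition \ref{build} to the almost optimal fields of Section \ref{s6}. For large $N$ we get ropes of length at most $R^3$, with $\Lk\ge N$ and components of length at most $\theta_N$.\qed

\section{Proof of Proposition \ref{num}}\label{s9}

G. Wang and M. Zhang \cite{WZ} proved the sharp curl--Sobolev inequality on $S^3$. It is conformally invariant, and on $\R^3$ it states that smooth, compactly supported, divergence--free fields satisfy
$$|H(B)|\le(16\pi^2)^{-1/3}\,\|B\|_{3/2}^2 .$$
For $B\in\cB$ we have $\|B\|_{3/2}^2\le\rho^{2/3}=12^{-1/3}$. By the approximation in Section \ref{s6}, this gives the upper bound.

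For the lower bound we use cylindrical coordinates $(r,\varphi,z)$ and write $s=r^2+z^2$. Let $V=\frac12r(1-s)e_\varphi$ in the unit ball and $V=0$ outside. In the ball, the field $B_1=\curl V$ is Hill's spherical vortex, and
$$q:=|B_1|^2=(1-s)^2-2r^2(1-s)+r^2s .$$
For fixed $s$, this is affine in $r^2\in[0,s]$, with extreme values $(1-s)^2$ and $(1-2s)^2$. Hence $q\le1$. Let $B_2=(1-q)e_\varphi$ in the ball and $B_2=0$ outside. Then $B=B_1+B_2$ is divergence--free, $|B|^2=q+(1-q)^2\le1$ and $\|B\|_1\le4\pi/3$.

Each of $B_1$ and $B_2$ is invariant under a reflection, and so has zero helicity. Therefore
$$H(B)=2\int V\cdot B_2=\int_{s\le1}r(1-s)(1-q)\,dx .$$
The measure $r(1-s)\,dx$ on the ball has mass $\pi^2/12$. Under its normalization, $s$ has density $6s(1-s)$, while $r^2/s$ is independent of $s$ and has mean $3/4$. The mean of $q$ is thus
$$\frac3{10}-2\cdot\frac34\cdot\frac15+\frac34\cdot\frac3{10}=\frac9{40},$$
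and $H(B)=31\pi^2/480$. By \eqref{scale},
$$w_*\ge12^{-1/3}\,\frac{31\pi^2}{480}\Bigl(\frac{4\pi}3\Bigr)^{-4/3}>0.041 .$$
This concludes the proof.\qed

\end{document}
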